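\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ngo}{\mathfrak n}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Gl}{\mathsf{GL}}
\newcommand{\Or}{\mathsf{O}}
\newcommand{\Qb}{\mathsf{Q}_\beta}
\newcommand{\Slb}{\mathsf{SL}_\beta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\unm}{\tfrac12}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\divg}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
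\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{teointro}{Theorem}
\renewcommand{\theteointro}{\Alph{teointro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The Type-III Ricci flow on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Type-III Ricci flow on a closed manifold has blow-down limits which are expanding Ricci solitons. No assumption is made on dimension, diameter, volume or symmetry. These limits are bundles of nilsolitons, they occur along a set of times of logarithmic density one, and they are non-flat unless the manifold is an infranilmanifold. As an application, the diameter of such a flow is at most $t^{1/2+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow solution $(M^n,g(t))_{t\in[0,\infty)}$ is of \emph{Type III} if $|\Rm|\le K/t$ for some constant $K$. Its \emph{blow-downs} are the solutions $t_j^{-1}g(t_jt)$, where $t_j\to\infty$, pointed at some $x_j\in M$. They may collapse. However, their pull-backs by exponential maps subconverge smoothly, and these local limits fit together to a Ricci flow on an \'etale groupoid \cite{Lot07}. Such a \emph{blow-down limit} is an \emph{expanding soliton} if at each time $t>0$ it satisfies
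\[
2\Ric+\tfrac1t\, g+\mathcal L_Xg=0
\]
for locally defined vector fields $X$.

For homogeneous solutions the blow-down limits are well understood. Immortal homogeneous solutions are of Type III \cite{Boh15}, and B\"ohm and Lafuente proved that they subconverge to expanding solitons \cite{BL18}. They also showed that on a solvable Lie group of real type the limit is independent of the initial metric \cite{BL19}. Chen, Chen and Zhu have recently extended this to all simply-connected homogeneous spaces \cite{CCZ26}. The question behind these works, recalled in the introduction of \cite{BL18}, is whether expanding solitons also arise from Type-III solutions without any symmetry. Our first main result says that on closed manifolds they do.

\begin{teointro}\label{thmA}
Let $(M^n,g(t))$ be a Type-III Ricci flow on a closed, connected manifold. Then there are a set $I\subset[1,\infty)$ of logarithmic density one and points $x(t)\in M$ with the following property. For any sequence $t_j\to\infty$ in $I$, every limit of the blow-downs pointed at $x(t_j)$ is an expanding soliton. If $M$ is not diffeomorphic to an infranilmanifold, then these limits satisfy $\scal\le-\frac1{2t}$; in particular they are not flat.
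\end{teointro}

Logarithmic density one means that $\frac1{\log T}\int_{I\cap[1,T]}\frac{dt}t\to1$ as $T\to\infty$.

In the absence of collapse the limits are Einstein, see \cite{Ham99}, \cite{FIN05}. In the collapsed case they need not be gradient solitons. Lott proved convergence to expanding solitons in dimension three, assuming that the diameter is $O(\sqrt t)$ \cite{Lot10}; the Type-III condition is automatic in that dimension \cite{Bam18}. In higher dimensions there are results under a diameter bound and further hypotheses \cite{Hua19}, and for invariant solutions on principal bundles over a compact base, with abelian \cite{Lot10} or, in special cases, nilpotent structure group \cite{GS21}, \cite{Gin24}. Without a diameter bound there is no fixed bundle to work on: different parts of $M$ can collapse along different nilpotent groups, and these may change with time.

The limit solitons have a rigid local structure.

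\begin{teointro}\label{thmB}
At time one, each limit in Theorem \ref{thmA} is locally isometric to
\[
\big(\mathsf N\times\Sigma,\;G_y+g_\Sigma\big),
\]
where $\mathsf N$ is a nilpotent Lie group and $(G_y)_{y\in\Sigma}$ is a family of left-invariant metrics on $\mathsf N$ such that:
\begin{itemize}
\item[(i)] every $G_y$ is a nilsoliton, with $\Ric(G_y)=\unm(D-\Id)$ for a fixed derivation $D$;
\item[(ii)] the map $y\mapsto G_y$ into the symmetric space of scalar products is harmonic;
\item[(iii)] $\Ric(g_\Sigma)=-\unm g_\Sigma+\tfrac14\tr\big(G^{-1}dG\,G^{-1}dG\big)$.
\end{itemize}
\end{teointro}

Either factor may be a point. For abelian $\mathsf N$, conditions (ii) and (iii) are the harmonic-Einstein equations of \cite{Lot07}.

The points $x(t)$ are far from exceptional. Let $r=r(n,K)>0$ be the radius fixed in Section \ref{sec_entropy}. Call $(y,t)$ an \emph{$\epsilon$-soliton point} if, on the ball of radius $r$, the pull-back of $g(t)/t$ by the exponential map at $y$ is $\epsilon$-close in $C^{\lfloor1/\epsilon\rfloor}$ to an expanding soliton of the form described in Theorem \ref{thmB}. Looking back from an arbitrary point of space-time, one sees such points at most scales:

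\begin{teointro}\label{thmC}
Let $(M^n,g(t))$ be as in Theorem \ref{thmA} and let $\epsilon>0$. Then for all sufficiently large $T$ and all $x\in M$, the conjugate heat kernel measures $\nu_{x,T;t}$ based at $(x,T)$ satisfy
\[
\frac1{\log T}\int_1^T\nu_{x,T;t}\big(\{y:(y,t)\text{ is not an $\epsilon$-soliton point}\}\big)\,\frac{dt}t\le\epsilon .
\]
\end{teointro}

We do not know whether the blow-down limits are solitons for all sequences of times and all choices of base points.

Integrating the curvature bound only gives $\diam(M,g(t))\le Ct^{C(n)K}$. Our last main result shows that the bound $O(\sqrt t)$ assumed in \cite{Lot10} always holds up to an arbitrarily small loss in the exponent.

\begin{teointro}\label{thmD}
Let $(M^n,g(t))$ be as in Theorem \ref{thmA} and let $\epsilon>0$. Then for all large $t$, the manifold $(M,g(t))$ is covered by at most $t^\epsilon$ balls of radius $\sqrt t$, and
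\[
\diam(M,g(t))\le t^{1/2+\epsilon}.
\]
If $M$ is not diffeomorphic to an infranilmanifold, then $\vol(M,g(t))\ge t^{1/2-\epsilon}$ for all large $t$.
\end{teointro}

Compact quotients of $\mathrm{Sol}^3$ show that both exponents $1/2$ are optimal.

Let us describe the proofs and the organization of the paper. In Section \ref{sec_nil} we apply the $\beta$-volume, which underlies the Lyapunov function of \cite{BL18}, \cite{BL19}, to the orbits of a nilpotent algebra of Killing fields. This use of the $\beta$-volume, and the estimate for its Laplacian, go back to \cite{BL23} and rest on Lauret's inequality \cite{Lau10}. In Section \ref{sec_entropy} we introduce an entropy for conjugate heat flows in which the volume is weighted by the number of short geodesic loops. It is bounded from below regardless of collapse. We do not prove a monotonicity formula for it. Instead, in Section \ref{sec_random} we choose the time and the base point at random and pass to a probability measure on local blow-down limits, in the spirit of \cite{Gar83} and \cite{BS01}. On these limits the short loops become Killing fields, and the $\beta$-volume is defined. It depends only measurably on the limit, but this is enough to integrate by parts. In Section \ref{sec_ineq} we deduce that the average growth rate of the entropy is non-positive, and in Section \ref{sec_equality} that it vanishes only if almost every limit is a soliton. The four theorems are proved in Section \ref{sec_proofs}.

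\section{Nilpotent algebras of Killing fields}\label{sec_nil}

In this section we collect the algebraic and local geometric facts that we need. Symmetric $2$-tensors are identified with endomorphisms throughout.

Let $\ngo$ be a nilpotent Lie algebra with bracket $\mu$, and set $\pi(E)\mu=E\mu(\cdot,\cdot)-\mu(E\cdot,\cdot)-\mu(\cdot,E\cdot)$ for endomorphisms $E$. The left-invariant metric defined by a scalar product $G$ on $\ngo$ has Ricci and scalar curvature given by
\begin{equation}\label{eqn_ricn}
\la\Ric_\ngo,E\ra=\tfrac14\la\pi(E)\mu,\mu\ra,\qquad\scal_\ngo=-\tfrac14|\mu|^2 .
\end{equation}
For a subspace $V\subset\ngo$ we put $h_V(G)=\unm\log\det G|_V$, computed in a fixed basis of $V$. A change of basis adds a constant.

\begin{proposition}\label{prop_git}
To every nilpotent Lie algebra $\ngo$ one can assign ideals $V_1\subset\dots\subset V_m=\ngo$ and numbers $c_1,\dots,c_m>0$, compatibly with isomorphisms, so that the following holds. Let $G$ be a scalar product on $\ngo$, let $\Pi_i$ be the orthogonal projection onto $V_i$, and set
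\[
D=\sum c_i\Pi_i,\qquad h(G)=\sum c_ih_{V_i}(G).
\]
\begin{itemize}
\item[(i)] $|D|^2=\tr D\le\dim\ngo$. In each dimension only finitely many tuples $(c_i)$ occur.
\item[(ii)] $\la\Ric_\ngo,D\ra\ge0$, with equality if and only if $D$ is a derivation.
\item[(iii)] There is a real number $w(\ngo,G)$, invariant under isometric isomorphisms, such that $w(\ngo,G)-h_\ngo(G)+h(G)$ does not depend on $G$.
\end{itemize}
Moreover, $V_i$, $c_i$ and $w$ are Borel functions of the structure constants in an orthonormal basis.
\end{proposition}

\begin{proof}
If $\ngo$ is abelian, take $V_1=\ngo$, $c_1=1$ and $w=0$. Otherwise we use the stratification of the space of brackets on $\RR^k$, $k=\dim\ngo$; see \cite{Lau10}, \cite{BL21}, \cite{BL18} and the summary in \cite[\S3, \S5]{BL19}.

The non-zero brackets are the disjoint union of finitely many $\Gl(k)$-invariant strata $\Or(k)\cdot U_\beta$, labelled by symmetric matrices $\beta$ of trace $-1$. Put $D_\beta=\Id+\beta/|\beta|^2$. Let $d_1>\dots>d_m$ be its eigenvalues, $V_i$ the sum of its first $i$ eigenspaces, and $\Qb$ the stabilizer of this flag. For $q\in\Qb$ let $q_i$ be the induced map on $V_i/V_{i-1}$, and let $\Slb$ be the kernel of the homomorphism
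\[
\lambda(q)=\sum(1-d_i)\log|\det q_i| .
\]
The facts we need are these:
\begin{itemize}
\item[(a)] $U_\beta$ is an open, $\Qb$-invariant subset of the sum of the eigenspaces of $\pi(D_\beta)$ with non-negative eigenvalues;
\item[(b)] if $q\in\Gl(k)$ and $q\cdot U_\beta$ meets $U_\beta$, then $q\in\Qb$;
\item[(c)] $0\notin\overline{\Slb\cdot\mu}$ for $\mu\in U_\beta$;
\item[(d)] $D_\beta>0$ if the stratum contains a nilpotent Lie bracket.
\end{itemize}

Identify $\ngo$ with $\RR^k$ so that $\mu\in U_\beta$, and put $c_i=d_i-d_{i+1}$, where $d_{m+1}=0$. By (a) and (d) the $V_i$ are ideals, and by (b) they do not depend on the identification. Every scalar product is of the form $G=\la q\,\cdot,q\,\cdot\ra$ with $q\in\Qb$. The map $q$ is an isometric isomorphism onto $(\RR^k,q\cdot\mu)$ and carries $D$ to $D_\beta$. Thus $|D|^2=\tr D=k-|\beta|^{-2}$, and (ii) follows from (a) and \eqref{eqn_ricn}. Define
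\[
w(\ngo,G)=-|\beta|^{-2}\log\inf\{|aq\cdot\mu|:a\in\Slb\},
\]
which is finite by (c) and an isometric invariant by (b). Both $w$ and $\lambda(q)=h_\ngo(G)-h(G)$ are unchanged when $q$ is multiplied by an element of $\Slb$, and both increase by $\tau|\beta|^{-2}$ when it is multiplied by $e^\tau$. This gives (iii).

Finally, the map sending a bracket to its $D$ has a $\sigma$-compact graph, hence is Borel, and the infimum above is upper semicontinuous on this graph.
\end{proof}

From now on $\ngo$ is a nilpotent Lie algebra of Killing fields on a connected, real analytic Riemannian manifold, not necessarily complete. At each point it carries the bilinear forms
\[
G(X,X')=\la X,X'\ra,\qquad\hat G(X,X')=\la X,X'\ra+\la\nabla X,\nabla X'\ra .
\]
The second one is always positive definite. The point is called \emph{regular} if $G$ is positive definite as well.

\begin{lemma}\label{lem_regular}
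Almost every point is regular.
\end{lemma}

\begin{proof}
By analyticity it suffices to find one regular point. Choose $x$ where the rank of $G$ is maximal, so that the orbits form a foliation near $x$. Let $X\in\ngo$ vanish at $x$. Its flow preserves $\hat G_x$, so $\ad X$ is skew-symmetric. Being nilpotent, it is zero. Therefore $(\nabla X)_x$ vanishes on the tangent space of the leaf. It also takes values in that space, because $X$ is tangent to the foliation and $X(x)=0$. Since $(\nabla X)_x$ is skew-symmetric, it vanishes, and $X=0$.
\end{proof}

At regular points we identify $\ngo$ with the tangent space of the orbit and extend $D$ by zero on the orthogonal, \emph{horizontal} space. For horizontal $\xi$, the shape operator $L_\xi$ of the orbit is given by $\la L_\xi X,X'\ra=\la\nabla_\xi X,X'\ra$; it is symmetric. We write $h_V,h$ for the functions $h_V(G),h(G)$ on the regular set, and $\hat h_V,\hat h$ for the everywhere defined functions $h_V(\hat G),h(\hat G)$. If $V$ is an ideal, these functions are constant along the orbits, since $\tr(\ad X|_V)=0$.

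\begin{lemma}\label{lem_laplace}
On the regular set we have
\[
\divg D=-\nabla h,\qquad\Delta h=-\la\Ric,D\ra+Q
\]
with $Q\ge0$. If $Q$ vanishes on an open set, then on that set the horizontal distribution is integrable, every $L_\xi$ preserves every $V_i$, and $D$ is a derivation.
\end{lemma}

\begin{proof}
Let $V$ be an ideal with orthogonal projection $\Pi$. Let $(X_a)$ be a basis of $V$ which is orthonormal at the given point, and put $G_{ab}=\la X_a,X_b\ra$. From $\Pi=\sum G^{ab}X_a\otimes X_b$ we get
\[
\divg\Pi=\sum\nabla_{X_a}X_a-\sum X_a(G_{ab})X_b=-\nabla h_V ,
\]
because $\nabla_{X_a}X_a=-\unm\nabla G_{aa}$ and $\sum_aX_a(G_{ab})=-\tr(\ad X_b|_V)=0$. Next, Bochner's formula gives
\[
\Delta h_V+\la\Ric,\Pi\ra=\sum|\nabla X_a|^2-\unm\sum|\nabla G_{ab}|^2 .
\]
Split the right-hand side into its tangential, mixed and horizontal parts. The same formula, applied on the orbit where $h_V$ is constant, shows that the tangential part is $\la\Ric_\ngo,\Pi\ra$. If $\xi,\xi'$ run through a horizontal orthonormal frame, the mixed part is $2\sum|L_\xi\Pi|^2-2\sum|\Pi L_\xi\Pi|^2$, and the horizontal part is $\frac14\sum|\Pi[\xi,\xi']|^2$. Summing over the $V_i$ we obtain the second identity with
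\[
Q=\la\Ric_\ngo,D\ra+\sum_ic_i\Big(2\sum_\xi|(\Id-\Pi_i)L_\xi\Pi_i|^2+\tfrac14\sum_{\xi,\xi'}|\Pi_i[\xi,\xi']|^2\Big).
\]
Now apply Proposition \ref{prop_git}, (ii).
\end{proof}

Suppose that the horizontal distribution is integrable. Then the metric is locally of the form $G_y+g_\Sigma$ on $\mathsf N\times\Sigma$, and $L=\unm G^{-1}dG$ is a one-form on $\Sigma$ with values in $\operatorname{End}(\ngo)$. O'Neill's formulae \cite[9.36]{Bes87} read
\begin{equation}\label{eqn_oneill}
\begin{aligned}
(\Ric+\nabla^2h_\ngo)|_\ngo&=\Ric_\ngo-\divg_\Sigma L,\\
(\Ric+\nabla^2h_\ngo)(\xi,\xi')&=\Ric_\Sigma(\xi,\xi')-\tr(L_\xi L_{\xi'}).
\end{aligned}
\end{equation}
The map $y\mapsto G_y$ is harmonic if and only if $\divg_\Sigma L=0$. For a function $\psi$ on $\Sigma$ we have
\begin{equation}\label{eqn_basic}
\nabla^2\psi|_\ngo=L_{\nabla\psi},\qquad\Delta\psi=\Delta_\Sigma\psi+\la\nabla h_\ngo,\nabla\psi\ra .
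\end{equation}

\begin{definition}\label{def_standard}
The pair $(g,\ngo)$ is a \emph{standard soliton} if all points are regular and, with $D_\ngo=2\Ric_\ngo+\Id_\ngo$ extended by zero,
\begin{itemize}
\item[(i)] the horizontal distribution is integrable;
\item[(ii)] $D_\ngo$ and all $L_\xi$ are derivations of $\ngo$, and $[D_\ngo,L_\xi]=0$;
\item[(iii)] $2\Ric+2\nabla^2h_\ngo+g=D_\ngo$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem_standard}
An $n$-dimensional standard soliton has the local form described in Theorem \ref{thmB}, and locally it satisfies $2\Ric+g+\mathcal L_Xg=0$. Moreover,
\begin{equation}\label{eqn_scal}
\scal=-\unm(n-\dim\ngo)+\scal_\ngo-|\nabla h_\ngo|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $L_\xi$ is a derivation, $G_y$ varies by automorphisms, and the derivative of $D_\ngo$ in direction $\xi$ is $[D_\ngo,L_\xi]=0$. So $D_\ngo$ is a fixed derivation. Together with \eqref{eqn_oneill} this gives the three statements of Theorem \ref{thmB}. The automorphisms $\exp(\tau D_\ngo)$ of $\mathsf N$ generate a vector field $X_0$ on $\mathsf N\times\Sigma$ with $\mathcal L_{X_0}g=2D_\ngo$, and we may take $X=\nabla h_\ngo-\unm X_0$. Finally, $\Delta_\Sigma h_\ngo=\tr\divg_\Sigma L=0$. Hence $\Delta h_\ngo=|\nabla h_\ngo|^2$, and \eqref{eqn_scal} is the trace of condition (iii).
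\end{proof}

\section{Short loops and entropy}\label{sec_entropy}

In this section we define the entropy and establish its elementary properties. Fix a solution as in Theorem \ref{thmA}, and put $s=\log t$ and $g_s=e^{-s}g(e^s)$. Then
\begin{equation}\label{eqn_flow}
\partial_sg=-2\Ric-g,\qquad s\in\RR,
\end{equation}
and by Shi's estimates \cite{Shi89} the curvature and each of its derivatives are uniformly bounded. Constants $c,C>0$ may depend on this solution, but not on $s$ or on the conjugate heat flows considered below.

Let $\cP$ be the space of triples $p=(x,s,e)$, where $e:\RR^n\to(T_xM,g_s)$ is a linear isometry. Write $B_R\subset\RR^n$ for the ball of radius $R$, and let $\pi_p=\exp_x\circ\,e$ be defined using $g_s$. Choose $r=r(n,K)\in(0,\frac1{100})$ so small that all $\pi_p$ are local diffeomorphisms on $B_{100r}$, and that for $|a|\le r$ the metrics $\pi_p^*g_{s+a}$ on this ball are $C^2$-close to the Euclidean metric at scale $r$. All their derivatives are uniformly bounded.

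For each $v\in B_{10r}$ with $\pi_p(v)=x$ there is a unique embedding $\gamma:B_{20r}\to B_{30r}$ with $\gamma(0)=v$ and $\pi_p\circ\gamma=\pi_p$. These maps form the fundamental pseudogroup $\Gamma_p$. They are isometric for all the metrics $\pi_p^*g_{s+a}$, and two points of $B_{5r}$ with the same image differ by a unique $\gamma\in\Gamma_p$.

Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ which equals $1$ on $[0,2r]$ and is supported in $[0,3r)$. We count short geodesic loops, including the trivial one, by
\[
\cN(x,s)=\sum_{\gamma\in\Gamma_p}\zeta(|\gamma(0)|)\ \ge1 .
\]

\begin{lemma}\label{lem_loops}
The function $\log\cN$ is smooth, and each of its space-time derivatives is uniformly bounded. Moreover $\#\Gamma_p\le C\,\cN(x,s)$, and $\pi_p|_{B_r}$ is at most $\cN(x,s)$-to-one.
\end{lemma}

\begin{proof}
A subset of $B_{10r}$ of diameter at most $r$ contains at most $\cN(x,s)$ preimages of $x$, since the segments joining one of them to the others project to distinct short loops. This bounds $\#\Gamma_p$. For $v\in B_r$ and $|a|<r$ we have
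\[
\cN(\pi_p(v),s+a)=\sum_{\gamma\in\Gamma_p}\zeta\big(d_a(v,\gamma v)\big),
\]
where $d_a$ is the distance of $\pi_p^*g_{s+a}$. Each summand has bounded derivatives, which proves the first claim. Finally, if $v$ and $\gamma v$ lie in $B_r$, then $|\gamma(0)|\le2r$.
\end{proof}

A \emph{conjugate heat flow} is a family of probability measures $\nu_s=u\,dV_{g_s}$, where $u=e^{-f}$ is a smooth positive solution of
\[
\partial_su=-\Delta u+(\scal+\tfrac n2)u .
\]
It always extends backwards to $s=-\infty$. We use the notation
\[
Z=2\Ric+2\nabla^2f+g,\qquad Y\psi=\partial_s\psi-\la\nabla f,\nabla\psi\ra,
\]
as well as $\divg_fW=\divg W-\la\nabla f,W\ra$ and $\Delta_f=\divg_f\nabla$. Then $\frac d{ds}\int\psi\,d\nu_s=\int Y\psi\,d\nu_s$ for every smooth $\psi$, and $Yf=-\unm\tr Z$. Define
\[
\cH(s)=\int_M(f+\log\cN)\,d\nu_s,\qquad\cT(s)=\int_M\tr Z\,d\nu_s .
\]
One should think of $\cH$ as the logarithm of the number of unit balls over which $\nu_s$ is spread.

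\begin{lemma}\label{lem_entropy}
For a conjugate heat flow on $(-\infty,S+1]$ the following holds.
\begin{itemize}
\item[(i)] $\cT'=\int(|Z|^2-\tr Z)\,d\nu_s$ and $\cT\ge-C$. For $s\le S$ we have $\cT(s)\le2n$.
\item[(ii)] $\cH'=\int(Y\log\cN-\unm\tr Z)\,d\nu_s\le C$.
\item[(iii)] $\cH(s)\le\log\int_M\cN\,dV_{g_s}$. For $s\le S$ we have $\cH(s)\ge-C$.
\item[(iv)] $\int|\nabla f|^4\,d\nu_s\le C\int|\nabla^2f|^2\,d\nu_s$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\cT=n+2\mathcal F$ with $\mathcal F=\int(\scal+|\nabla f|^2)\,d\nu_s$, so $\cT\ge-C$. In the normalization \eqref{eqn_flow}, Perelman's formula \cite[\S1]{Per02} reads $\mathcal F'=\mathcal F+2\int|\Ric+\nabla^2f|^2d\nu_s$, which is the stated identity. It implies $\cT'\ge\cT^2/n-\cT$. If $\cT(s)>2n$, then $\cT$ would blow up before time $s+1$. This proves (i).

For (ii), notice that $\int Y\log\cN\,d\nu_s=\int(\partial_s-\Delta)\log\cN\,d\nu_s$ is bounded. The upper bound in (iii) is Jensen's inequality. For the lower bound, apply the parabolic mean value inequality to $\pi_p^*u$ on $B_r\times(-r,r)$. By Lemma \ref{lem_loops} its integral over each time slice is at most $\cN(x,s)$, so $u(x,s)\le C\,\cN(x,s)$. Finally, (iv) follows from $\int\divg_f(|\nabla f|^2\nabla f)\,d\nu_s=0$ and the Cauchy-Schwarz inequality.
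\end{proof}

\section{Random blow-down limits}\label{sec_random}

The goal of this section is to construct a probability measure on local blow-down limits, and to show that one can integrate by parts with respect to it.

Let a conjugate heat flow on $(-\infty,S+1]$ be given. To $p=(x,s,e)\in\cP$ with $s\le S$ we associate the quadruple $\omega(p)=(g,\cN,\sigma,u)$. Its entries $g$, $\cN$, $u$ are
\[
\pi_p^*g_{s+a},\qquad\frac{\cN(\pi_p(v),s+a)}{\cN(x,s)},\qquad\frac{u(\pi_p(v),s+a)}{u(x,s)},
\]
defined for $(v,a)\in B_{100r}\times(-1,1)$. The remaining entry is the measure
\[
\sigma=\frac1{\cN(x,s)}\sum_{\gamma\in\Gamma_p}\delta_{(\gamma(0),\,d\gamma_0)}
\]
on the space of $1$-jets $B_{10r}\times\Gl(n)$. Its mass is bounded by Lemma \ref{lem_loops}.

Let $\Omega$ be the closure of the set of all these quadruples, with respect to $C^\infty_{\rm loc}$ convergence of tensors and vague convergence of measures. It is a Polish space, and its elements will be called \emph{models}. The triple $(g,\cN,\sigma)$ ranges over a compact set. In every model $g$ solves \eqref{eqn_flow}, so its time slices are real analytic \cite{Kot13}. The function $f=-\log u$ is defined near the origin.

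For $z=(v,a)$ let $\Phi_z:\cP\to\cP$ be the following diffeomorphism. First transport the frame in parallel along the geodesic from $x$ to $\pi_p(v)$. Then transport it from time $s$ to time $s+a$ by $\partial_se=(\Ric+\unm)e$. The first step preserves the natural volume on the frame bundle, and the second one multiplies it by the ratio of the volume forms. Thus the Jacobian of $\Phi_z$ with respect to the measure $u\,dV\,de\,ds$ is
\[
J_z(\omega)=u(v,a)\,\frac{dV_{g_a}}{dV_{g_0}}(v),\qquad\omega=\omega(p).
\]

Let $\mathcal C=B_r\times(-r,r)$. We denote by $T_0\omega$ the restriction of a model to $\mathcal C$ and $B_r\times\Gl(n)$. For $z\in\mathcal C$, the quadruple $T_0\omega(\Phi_zp)$ can be computed from $\omega(p)$: one passes to normal coordinates at $z$, conjugates the local isometries by this change of coordinates, divides $\cN$ and $\sigma$ by $\cN(z)$, and divides $u$ by $u(z)$. Here a local isometry is recovered from its $1$-jet by means of the exponential map. All these operations are continuous. They define a \emph{shift} $T_z\omega$, depending continuously on $(z,\omega)$ as long as $u(z)>0$. The first three entries of $T_z\omega$ are defined even when $u(z)=0$.

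A \emph{field} is a Borel function $\psi$ of restricted models, possibly tensor-valued. On each model it defines the function or tensor field $z\mapsto\psi(T_z\omega)$ on $\mathcal C$, and derivatives of $\psi$ are understood in this sense. We keep writing $\partial_s$ for the time derivative.

\begin{lemma}\label{lem_haar}
Each model carries a nilpotent Lie algebra $\ngo$ of vector fields on $B_{10r}$ which are Killing at all times. It is a Borel function of $T_0\omega$, independent of $u$ and compatible with shifts. There is a real-valued field $\Psi$, independent of $u$, such that on each model
\[
\Psi+\log\cN+\hat h\quad\text{is constant on }\mathcal C .
\]
\end{lemma}

\begin{proof}
Write $\omega=\lim\omega(p_j)$. After passing to a subsequence, the $\Gamma_{p_j}$ converge to a closed pseudogroup $\Gamma$, which is isometric at all times. By \cite[\S3]{Fuk88}, $\Gamma$ is a Lie group germ acting smoothly, and its Lie algebra $\ngo$ is nilpotent. Taking $1$-jets, we view a neighbourhood of the identity in $\Gamma$ as a submanifold of $\RR^n\times\mathfrak{gl}(n)$. Its tangent space consists of the pairs $(X(0),\nabla X(0))$, $X\in\ngo$, and the Euclidean scalar product restricts to $\hat G$.

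The measure $\sigma$ is supported in $\Gamma$. Near the identity it is invariant under small left translations, being a limit of normalized counting measures. It also charges every neighbourhood $U$ of the identity. Indeed, the jets with $|\gamma(0)|\le3r$ can be divided into a number of classes, depending only on $U$, such that $\gamma^{-1}\gamma'$ lies in a fixed compact subset of $U$ whenever $\gamma,\gamma'\in\Gamma_{p_j}$ are in the same class. One of the classes contains a definite fraction of the short loops. Consequently, near the identity $\sigma$ is a non-zero left Haar measure.

Dilate $\sigma$ about the identity by the factor $1/\epsilon$ and multiply it by $\epsilon^{-k}$. As $\epsilon\to0$, a non-zero locally finite limit exists precisely for $k=\dim\ngo$. It is $\theta$ times the Lebesgue measure of $(\ngo,\hat G)$, for some $\theta>0$. This shows that $\ngo$ and $\theta$ are determined by $\sigma$ and are Borel functions of it.

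Under a shift, the Killing fields are merely rewritten in new coordinates, while $\sigma$ is divided by $\cN(z)$. The Lebesgue measure of $\hat G_z$ is $\exp(\hat h_\ngo(z)-\hat h_\ngo(0))$ times that of $\hat G_0$. Hence $\log\theta+\log\cN+\hat h_\ngo$ is constant on $\mathcal C$. By Proposition \ref{prop_git}, (iii) we may take $\Psi=\log\theta+w(\ngo,\hat G)$.
\end{proof}

Now let $S_j\to\infty$, and let $\nu^j$ be conjugate heat flows on $(-\infty,S_j+1]$, with entropies $\cH_j$. Choose $s\in[0,S_j]$ uniformly, $x$ according to $\nu^j_s$, and the frame $e$ uniformly. Let $\PP_j$ be the law of $\omega(x,s,e)$, with expectation $\EE_j$. Inside expectations, fields are evaluated at the origin.

\begin{lemma}\label{lem_limit}
A subsequence of $(\PP_j)$ converges weakly to a probability measure $\PP$ on $\Omega$. The random variables $\|u\|_{C^2(\mathcal C)}$, $|\nabla^2f|^2$ and $|\nabla f|^4$ are $\PP$-integrable, and
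\begin{equation}\label{eqn_stationary}
\EE|Z|^2\le\EE\tr Z .
\end{equation}
Along the subsequence we have $\EE_j\tr Z\to\EE\tr Z$, and
\begin{equation}\label{eqn_rate}
\eta:=\lim_{j\to\infty}\frac{\cH_j(S_j)-\cH_j(0)}{S_j}=\EE\big[Y\log\cN-\unm\tr Z\big].
\end{equation}
\end{lemma}

\begin{proof}
For all $z\in B_{100r}\times(-1,1)$ we have $\EE_jJ_z=1$, and so $\EE_j\|u\|_{L^1}\le C$. Interior estimates for the conjugate heat equation bound the expectation of every $C^m$-norm of $u$ on every compact subset. Hence the sequence is tight. By Lemma \ref{lem_entropy}, (i) and (iv),
\[
\EE_j|Z|^2=\EE_j\tr Z+O(1/S_j)\le C,\qquad\EE_j|\nabla f|^4\le C .
\]
In particular $\tr Z$ and $Y\log\cN$ are uniformly integrable, and their expectations converge. The remaining claims follow from Lemma \ref{lem_entropy}, (ii) and the lower semicontinuity of the expectation of a non-negative continuous function.
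\end{proof}

We call $\PP$ a \emph{random limit} and $\eta$ its \emph{entropy rate}.

\begin{lemma}\label{lem_transport}
For every field $\psi\ge0$ and every $z\in\mathcal C$,
\begin{equation}\label{eqn_transport}
\EE\big[\psi(T_z\omega)J_z(\omega)\big]\le\EE\big[\psi(T_0\omega)\big],
\end{equation}
where the left integrand is zero if $u(z)=0$. As a consequence:
\begin{itemize}
\item[(i)] the origin is almost surely regular;
\item[(ii)] if a field is almost surely continuous near the origin and zero at the origin, then it almost surely vanishes near the origin.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\psi$ be bounded and continuous. For $\PP_j$, the change of variables $\Phi_z$ shows that the two sides agree up to an error $O(1/S_j)$, which comes from the ends of the time interval. The left integrand is continuous and non-negative, so in the limit we obtain \eqref{eqn_transport}. This is an inequality between finite Borel measures on a metric space, and it therefore holds for all Borel functions $\psi\ge0$.

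For (i), let $\psi$ be the indicator function of regularity, and average \eqref{eqn_transport} over $z\in B_\epsilon\times\{0\}$. By Lemma \ref{lem_regular} the left-hand side becomes the expected average of $J_z$, which tends to $1$ as $\epsilon\to0$. For (ii), apply \eqref{eqn_transport} to the norm of the field and to a countable dense set of $z$.
\end{proof}

A field is called \emph{admissible} if it is independent of $u$, is of class $C^1$ on each model, and is bounded together with its first space-time derivatives, uniformly over all models. No continuity in $\omega$ is required.

\begin{proposition}\label{prop_parts}
Let $W$ be a vector field which is a polynomial of degree at most three in $\nabla f$ with admissible coefficients, and let $\psi$ be an admissible function. Then
\[
\EE\divg_fW=0,\qquad\EE\,Y\psi=0 .
\]
\end{proposition}

\begin{proof}
Let $\psi$ be a component of an admissible field, or such a component multiplied by a compactly supported smooth function of $\nabla f$. Where $u>0$, the derivative of $z\mapsto\psi(T_z\omega)J_z(\omega)$ is bounded by a constant times $\|u\|_{C^2(\mathcal C)}$, since $\nabla u/u$ is bounded on the support of the second factor. The function is continuous and vanishes where $u=0$. It is therefore Lipschitz on $\mathcal C$, with an integrable Lipschitz constant.

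If $\psi\ge0$, then by \eqref{eqn_transport} the expectation of this function is maximal at $z=0$. By dominated convergence, its derivative at $z=0$ has expectation zero. Adding a constant, we may drop the assumption $\psi\ge0$. At the origin $\nabla J=-\nabla f$ and $\partial_sJ=\Delta_ff$. Thus
\begin{equation}\label{eqn_parts}
\EE[\nabla\psi-\psi\nabla f]=0,\qquad\EE[\partial_s\psi+\psi\,\Delta_ff]=0 .
\end{equation}

Apply the first identity to the components of $\varphi(\nabla f/R)\,W$, where $\varphi$ is a cut-off function equal to $1$ near $0$. Since $|\nabla^2f|^2$ and $|\nabla f|^4$ are integrable, we can let $R\to\infty$ and obtain $\EE\divg_fW=0$. For $W=\psi\nabla f$ this says that $\EE[\psi\Delta_ff]=-\EE\la\nabla f,\nabla\psi\ra$, and the second identity in \eqref{eqn_parts} becomes $\EE\,Y\psi=0$.
\end{proof}

\section{The entropy inequality}\label{sec_ineq}

We now apply Section \ref{sec_nil} to the Lie algebra $\ngo$ of Lemma \ref{lem_haar}. This yields fields $D$, $Q$ and $\nabla h$ on the regular set. The main result of this section is the following.

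\begin{theorem}\label{thm_ineq}
Every random limit satisfies
\[
2\eta+\EE\Big[\,|Z-D|^2+2Q+4\la D\nabla f,\nabla f\ra\Big]\le0 .
\]
In particular $\eta\le0$.
\end{theorem}

We first explain how to cut off near non-regular points. A Killing field satisfies $\nabla^2X=\Rm*X$ and $\partial_s\nabla X=\nabla\Rm*X$. Hence each space-time derivative of $\hat G$ is bounded by a multiple of $\hat G$, and each derivative of $\hat h$ is uniformly bounded. Set
\[
\rho=h-\hat h\in[-\infty,0],
\]
where the same bases are used for both terms. This is a field. It is constant along orbits, so that $D\nabla\rho=0$, and it equals $-\infty$ exactly at the non-regular points. The eigenvalues of $G$ with respect to $\hat G$ lie in $[0,1]$, whence
\begin{equation}\label{eqn_rho}
C\,(h_\ngo-\hat h_\ngo)\le\rho\le c\,(h_\ngo-\hat h_\ngo).
\end{equation}
Thus $G$ and $\hat G$ are uniformly equivalent on each set $\{\rho\ge-R\}$, and there all derivatives of $D$, $h$ and $\rho$ are uniformly bounded.

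For $R\ge1$ choose a smooth function $\chi_R$ which vanishes on $[-\infty,-2R]$, equals $1$ on $[-R,0]$, and satisfies $0\le\chi_R'\le2/R$. We abbreviate $\chi=\chi_R(\rho)$ and $\chi'=\chi_R'(\rho)$. Then $\chi$, $\chi D$ and $\chi\nabla h$ are admissible. By Lemma \ref{lem_transport}, (i), almost surely $\chi\to1$ as $R\to\infty$.

\begin{proof}[Proof of Theorem \ref{thm_ineq}]
Let $\kappa=2\,\EE\,Y\log\cN$, so that $\EE\tr Z=\kappa-2\eta$ by \eqref{eqn_rate}.

The field $\Psi$ of Lemma \ref{lem_haar} has uniformly bounded derivatives, so $R\arctan(\Psi/R)$ is admissible. Applying Proposition \ref{prop_parts} and letting $R\to\infty$ gives $\EE\,Y\Psi=0$, that is, $\EE\,Y\hat h=-\kappa/2$. The field $\int_{-\infty}^\rho\chi_R$ is admissible as well, so $\EE[\chi\,Y\rho]=0$. Therefore
\begin{equation}\label{eqn_Yh}
\EE[\chi\,Yh]=\EE[\chi\,Y\hat h]\longrightarrow-\kappa/2\qquad\text{as }R\to\infty .
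\end{equation}
Notice also that by \eqref{eqn_flow},
\begin{equation}\label{eqn_dsh}
\partial_sh=-\la\Ric,D\ra-\unm\tr D .
\end{equation}

We use Proposition \ref{prop_parts} twice more. By Lemma \ref{lem_laplace}, \eqref{eqn_dsh} and $D\nabla\rho=0$,
\begin{align*}
\divg_f(\chi D\nabla f)&=\chi\big(\la\nabla^2f,D\ra-\la\nabla h,\nabla f\ra-\la D\nabla f,\nabla f\ra\big)\\
&=\chi\big(\unm\la Z,D\ra+Yh-\la D\nabla f,\nabla f\ra\big).
\end{align*}
Taking expectations and using \eqref{eqn_Yh}, we find
\begin{equation}\label{eqn_ZD}
\EE\la Z,D\ra=\kappa+2\,\EE\la D\nabla f,\nabla f\ra .
\end{equation}
In the same way,
\[
\divg_f(\chi\nabla h)=\chi\big(Yh+\unm\tr D+Q\big)+\chi'\la\nabla\rho,\nabla h\ra .
\]
Here $\la\nabla\rho,\nabla h\ra=|\nabla\rho|^2+\la\nabla\rho,\nabla\hat h\ra\ge-\frac14|\nabla\hat h|^2$, so the last term is at least $-C/R$. Fatou's lemma yields
\begin{equation}\label{eqn_trD}
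\EE[\tr D+2Q]\le\kappa .
\end{equation}

Finally, we combine \eqref{eqn_stationary}, \eqref{eqn_ZD} and \eqref{eqn_trD} with $|D|^2=\tr D$:
\begin{align*}
\EE|Z-D|^2&\le\EE\tr Z-2\,\EE\la Z,D\ra+\EE\tr D\\
&\le(\kappa-2\eta)-\big(2\kappa+4\,\EE\la D\nabla f,\nabla f\ra\big)+(\kappa-2\,\EE Q).
\end{align*}
This is the claim.
\end{proof}

\section{The equality case}\label{sec_equality}

In this section we show that random limits consist of standard solitons. The reason is that the entropy is bounded from below at late times, and from above at time zero. Indeed, by Lemma \ref{lem_entropy}, (iii),
\[
\cH_j(S_j)-\cH_j(0)\ge-C-\log\int_M\cN\,dV_{g_0} .
\]
The right-hand side is finite, since $M$ is closed, and it is independent of $j$. Thus $\eta\ge0$, and Theorem \ref{thm_ineq} together with Lemma \ref{lem_transport} gives

\begin{corollary}\label{cor_equality}
Every random limit has $\eta=0$. Almost surely, the identities $Z=D$, $Q=0$ and $D\nabla f=0$ hold near the origin.
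\end{corollary}

It remains to identify $f$ and the geometry of the orbits. All computations in this section take place at time zero.

\begin{lemma}\label{lem_potential}
Almost surely, near the origin we have $\nabla f=\nabla h$ and
\begin{equation}\label{eqn_gradh}
|\nabla h|^2=\unm(\tr D-n)-\scal .
\end{equation}
\end{lemma}

\begin{proof}
Put $\psi=\unm(\tr D-n)-\scal-|\nabla f|^2$. The trace of $Z=D$ says that $\Delta_ff=\psi$. By the contracted Bianchi identity, $\divg Z-\nabla\tr Z=2\Ric(\nabla f)-\nabla\scal$. Since $\tr D$ is constant on each model, Lemma \ref{lem_laplace} gives
\begin{equation}\label{eqn_bianchi}
\nabla h=\nabla\scal-2\Ric(\nabla f).
\end{equation}
From $Z\nabla f=0$ we get $2\Ric(\nabla f)=-\nabla f-\nabla|\nabla f|^2$, and therefore $\nabla\psi=\nabla f-\nabla h$. Next, $\divg(D\nabla f)=0$ means that $\la\nabla h,\nabla f\ra=\la\nabla^2f,D\ra$. As $Q=0$, this implies
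\[
\Delta_fh=-\la\Ric+\nabla^2f,D\ra=\unm\big(\tr D-|D|^2\big)=0 .
\]
Consequently the vector field $W=\psi\,(\nabla f-\nabla h)$ almost surely satisfies
\[
\divg_fW=|\nabla f-\nabla h|^2+\psi^2 .
\]
Proposition \ref{prop_parts} applies to $\chi W$. By \eqref{eqn_bianchi} we have $|\nabla h|+|\nabla\rho|\le C(1+|\nabla f|)$ almost surely, so
\[
\EE[\chi\divg_fW]=-\EE\big[\chi'\la\nabla\rho,W\ra\big]\le\frac CR\,\EE\big[1+|\nabla f|^4\big].
\]
Now let $R\to\infty$ and use Lemma \ref{lem_transport}, (ii).
\end{proof}

\begin{lemma}\label{lem_free}
There is a constant $C_0$ with the following property. If the origin of a model is regular and \eqref{eqn_gradh} holds near it, then $\hat G\le C_0\,G$ on $B_r$.
\end{lemma}

\begin{proof}
Along a ray from the origin, \eqref{eqn_gradh} persists by analyticity up to the first non-regular point. There $\rho$ would tend to $-\infty$, whereas \eqref{eqn_gradh} gives $|\nabla\rho|\le C$. So all of $B_r$ is regular, and $|\nabla\rho|\le C$ on $B_r$.

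By \eqref{eqn_rho} it remains to bound $\rho(0)$ from below. Suppose that $\rho(0)\to-\infty$ along a sequence of such models. Then $h_\ngo-\hat h_\ngo\to-\infty$ uniformly on $B_r$. Choose bases of the Lie algebras which are $\hat G$-orthonormal at the origin. Along a subsequence the dimension is constant, and the metrics, the bases and the structure constants converge smoothly. In the limit we obtain a nilpotent Lie algebra of Killing fields of the same dimension, for an analytic metric, with no regular point in $B_r$. This contradicts Lemma \ref{lem_regular}.
\end{proof}

\begin{theorem}\label{thm_rigid}
For every random limit, almost surely $(g_0,\ngo)$ is a standard soliton on $B_r$ with $\hat G\le C_0\,G$. If $M$ is not diffeomorphic to an infranilmanifold, then almost surely $\dim\ngo<n$.
\end{theorem}

\begin{proof}
By the above results and analyticity, almost surely $B_r$ is regular, and on $B_r$ we have $Q=0$ and
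\begin{equation}\label{eqn_solh}
2\Ric+2\nabla^2h+g=D .
\end{equation}
By Lemma \ref{lem_laplace} the metric is locally of the form $G_y+g_\Sigma$, and $D$ is a derivation. Since the symmetric operators $L_\xi=\unm G^{-1}\xi(G)$ preserve each $V_i$, the orthogonal complement of $V_i$ in $\ngo$ is constant along $\Sigma$. Hence $D$ is constant along $\Sigma$ and commutes with $L_\xi$.

Write $w=w(\ngo,G)$, which equals $h_\ngo-h$ up to a constant. By \eqref{eqn_oneill} and \eqref{eqn_basic}, the restriction of \eqref{eqn_solh} to $\ngo$ is
\[
\divg_\Sigma L+L_{\nabla w}=E,\qquad E:=\Ric_\ngo+\unm(\Id-D).
\]
Differentiating $w$ and \eqref{eqn_ricn} along $\Sigma$, we obtain
\begin{align*}
\xi(w)&=\la\Id-D,L_\xi\ra,&\Delta_\Sigma w&=\la\Id-D,\divg_\Sigma L\ra,\\
\xi(\scal_\ngo)&=-2\la\Ric_\ngo,L_\xi\ra,&\Delta_\Sigma\scal_\ngo&=-2\la\Ric_\ngo,\divg_\Sigma L\ra-\sum_\xi|\pi(L_\xi)\mu|^2 .
\end{align*}
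Near the origin $\nabla f=\nabla h$, so $\Delta_f=\Delta_\Sigma+\la\nabla w,\nabla\,\cdot\,\ra$ on functions on $\Sigma$. It follows that
\[
\Delta_f(w-\scal_\ngo)=2|E|^2+\sum_\xi|\pi(L_\xi)\mu|^2 .
\]
The vector field $\chi\nabla(w-\scal_\ngo)$ is admissible, and for large $R$ we have $\chi=1$ on $B_r$ almost surely, by Lemma \ref{lem_free}. So the left-hand side has expectation zero. Thus $E=0$ and the $L_\xi$ are derivations. This holds almost surely at the origin, hence near it, hence on $B_r$.

In particular $D=D_\ngo$, and $\xi(w)=-2\la\Ric_\ngo,L_\xi\ra=0$ by \eqref{eqn_ricn}. So $h-h_\ngo$ is constant, and \eqref{eqn_solh} is condition (iii) of Definition \ref{def_standard}.

Finally, suppose that some model $\omega=\lim\omega(p_j)$ has regular origin and $\dim\ngo=n$. Then the orbit of the origin under the limit pseudogroup contains a closed ball of some radius $\epsilon>0$. Writing $p_j=(x_j,s_j,e_j)$, the diameter of the $\epsilon$-ball about $x_j$ in $(M,g_{s_j})$ tends to zero along a subsequence. Since $M$ is connected, so does $\diam(M,g_{s_j})$. The curvature is bounded, and hence $M$ is diffeomorphic to an infranilmanifold by the theorem on almost flat manifolds \cite{Gro78}, \cite{Ruh82}.
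\end{proof}

\section{Proof of the main theorems}\label{sec_proofs}

Before giving the proofs, we translate Theorem \ref{thm_rigid} into a statement about the original solution.

Let $\cM$ be the closure of $\{\pi_p^*g_s:p\in\cP\}$ in $C^\infty_{\rm loc}(B_{100r})$. It is compact, and we fix on it an $\Or(n)$-invariant distance, bounded by $1$, which induces its topology. Let $\cS\subset\cM$ be the set of metrics which on $B_r$ are standard solitons for some $\ngo$ with $\hat G\le C_0\,G$. If $M$ is not diffeomorphic to an infranilmanifold, we also require $\dim\ngo<n$.

The set $\cS$ is closed. Indeed, the Lie algebras subconverge as in the proof of Lemma \ref{lem_free}. The bound $\hat G\le C_0\,G$ keeps all points regular, and so the conditions of Definition \ref{def_standard} pass to the limit. Let $\delta(x,s)$ be the distance from $\pi_p^*g_s$ to $\cS$. It is independent of the frame, and it is uniformly continuous in $s$, uniformly in $x$.

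\begin{proposition}\label{prop_average}
As $S\to\infty$ we have
\[
\frac1S\int_0^S\!\!\int_M\delta(\cdot,s)\,d\nu_s\,ds\longrightarrow0,
\]
uniformly over all conjugate heat flows on $(-\infty,S+1]$.
\end{proposition}

\begin{proof}
Otherwise there are $S_j\to\infty$ and flows $\nu^j$ for which $\EE_j\delta$ stays bounded away from zero. Since $\delta$ is a bounded continuous function on $\Omega$, we obtain a random limit with $\EE\,\delta>0$. This contradicts Theorem \ref{thm_rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
If $\delta(y,\log t)$ is small enough in terms of $\epsilon$, then $(y,t)$ is an $\epsilon$-soliton point by Lemma \ref{lem_standard}. Apply Proposition \ref{prop_average} to the conjugate heat kernel, with $S=\log T-2$, and use Markov's inequality. The remaining times contribute at most $2/\log T$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
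There is a conjugate heat flow $\nu$ defined for all $s\in\RR$, obtained as a limit of flows on longer and longer intervals \cite{FIN05}. The parabolic Harnack inequality, applied in the charts $\pi_p$, gives $\nu_{s+a}\le C(a)\,\nu_s$ for all $a>0$ and all $s$. Define
\[
\delta_m(x,s)=\max_{|a|\le m}\delta(x,s+a),\qquad\varepsilon(s)=\min_{x\in M}\sum_{m\ge1}2^{-m}\delta_m(x,s),
\]
and let $x(e^s)$ be a point where the minimum is attained.

Given $m$, uniform continuity provides a finite set $A\subset[-m,m]$ such that $\delta_m(x,s)\le2^{-m}+\sum_{a\in A}\delta(x,s+a)$ for all $x$ and $s$. Hence
\begin{align*}
\varepsilon(s)&\le2^{-m}+\int_M\delta_m(\cdot,s)\,d\nu_{s+m+1}\\
&\le2^{1-m}+C(m)\sum_{a\in A}\int_M\delta(\cdot,s+a)\,d\nu_{s+a}.
\end{align*}
By Proposition \ref{prop_average} it follows that $\frac1S\int_0^S\varepsilon(s)\,ds\to0$. As $\varepsilon\ge0$, this implies that $\varepsilon(s)\to0$ along a set of density one. Let $I$ be the image of this set under $s\mapsto e^s$.

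Consider a limit $g_\infty(t)$ of the blow-downs pointed at $x(t_j)$, where $t_j\to\infty$ in $I$. For every $a\in\RR$ we have $\delta(x(t_j),\log t_j+a)\to0$. Since $\cS$ is closed, for every $t>0$ the metric $g_\infty(t)/t$ is a standard soliton near the base point.

This metric is real analytic, so its local Killing fields can be continued along any path, from chart to chart \cite{Nom60}. The identities of Definition \ref{def_standard} persist as long as the points remain regular. By \eqref{eqn_scal} the gradient of $h_\ngo$ is bounded, so $h_\ngo$ cannot tend to $-\infty$ and regularity is never lost. Thus $g_\infty(t)/t$ is everywhere locally a standard soliton. All the claims now follow from Lemma \ref{lem_standard}; if $\dim\ngo<n$, then \eqref{eqn_scal} gives $\scal(g_\infty(t))\le-\frac1{2t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Put $P(s)=\int_M\cN\,dV_{g_s}$. By Lemma \ref{lem_loops}, the integral of $\cN$ over any ball of radius $r$ in $(M,g_s)$ is at least
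\[
\frac1{\cN(x,s)}\int_{B_r}\pi_p^*(\cN\,dV)\ge c,
\]
where $x$ is its centre. A maximal family of disjoint $r$-balls therefore has at most $CP(s)$ members, and the concentric unit balls cover $M$. In particular $\diam(M,g_s)\le CP(s)$.

Let $S_j\to\infty$, and let $\nu^j$ be the conjugate heat flow with density $\cN/P$ at time $S_j+1$. By Lemma \ref{lem_entropy}, (ii) and (iii),
\[
\log P(S_j+1)=\cH_j(S_j+1)\le\cH_j(S_j)-\cH_j(0)+C .
\]
Every random limit has $\eta\le0$, so $\limsup_{s\to\infty}s^{-1}\log P(s)\le0$. This proves the first two claims.

For the last claim, let $\nu^j$ have constant density at time $S_j+1$. Then $\cT_j(S_j+1)\le C$. Since $\cT_j'\ge-n/4$, we get $\cT_j\le C$ on $[S_j,S_j+1]$. The integral $\int f\,d\nu^j_s$ has derivative $-\unm\cT_j$. It equals $\log\vol(M,g_{S_j+1})$ at the final time, and at time zero it is at least $-C$ by Lemma \ref{lem_entropy}, (iii). Hence
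\[
\log\vol(M,g_{S_j+1})\ge-C-\unm S_j\,\EE_j\tr Z .
\]
If $M$ is not diffeomorphic to an infranilmanifold, every random limit satisfies $\EE\tr Z=\EE\tr D\le n-1$, by Corollary \ref{cor_equality} and Theorem \ref{thm_rigid}. Therefore $\liminf_{s\to\infty}s^{-1}\log\vol(M,g_s)\ge-\frac{n-1}2$. The claim follows, since $\vol(M,g(t))=t^{n/2}\vol(M,g_{\log t})$.
\end{proof}

\begin{thebibliography}{Ham99}

\bibitem[Bam18]{Bam18} R.~H. Bamler, \emph{Long-time behavior of 3-dimensional Ricci flow: introduction}, Geom. Topol. \textbf{22} (2018), 757--774.

\bibitem[BS01]{BS01} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001), no.~23.

\bibitem[Bes87]{Bes87} A.~L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem[B\"oh15]{Boh15} C.~B\"ohm, \emph{On the long time behavior of homogeneous Ricci flows}, Comment. Math. Helv. \textbf{90} (2015), 543--571.

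\bibitem[BL18]{BL18} C.~B\"ohm and R.~A. Lafuente, \emph{Immortal homogeneous Ricci flows}, Invent. Math. \textbf{212} (2018), 461--529.

\bibitem[BL19]{BL19} C.~B\"ohm and R.~A. Lafuente, \emph{The Ricci flow on solvmanifolds of real type}, Adv. Math. \textbf{352} (2019), 516--540; arXiv:1707.04186.

\bibitem[BL21]{BL21} C.~B\"ohm and R.~A. Lafuente, \emph{Real geometric invariant theory}, in: Differential geometry in the large, London Math. Soc. Lecture Note Ser. 463, Cambridge Univ. Press, 2021.

\bibitem[BL23]{BL23} C.~B\"ohm and R.~A. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. \textbf{36} (2023), 591--651.

\bibitem[CCZ26]{CCZ26} H.~Chen, Z.~Chen and F.~Zhu, \emph{Blow-down limits and collapse of immortal homogeneous Ricci flows}, arXiv:2612.25646.

\bibitem[FIN05]{FIN05} M.~Feldman, T.~Ilmanen and L.~Ni, \emph{Entropy and reduced distance for Ricci expanders}, J. Geom. Anal. \textbf{15} (2005), 49--62.

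\bibitem[Fuk88]{Fuk88} K.~Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. \textbf{28} (1988), 1--21.

\bibitem[Gar83]{Gar83} L.~Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. \textbf{51} (1983), 285--311.

\bibitem[Gin24]{Gin24} S.~Gindi, \emph{Ricci flows with nilpotent symmetry and zero bundle curvature}, arXiv:2410.13188.

\bibitem[GS21]{GS21} S.~Gindi and J.~Streets, \emph{Four-dimensional generalized Ricci flows with nilpotent symmetry}, arXiv:2109.07562.

\bibitem[Gro78]{Gro78} M.~Gromov, \emph{Almost flat manifolds}, J. Differential Geom. \textbf{13} (1978), 231--241.

\bibitem[Ham99]{Ham99} R.~S. Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. \textbf{7} (1999), 695--729.

\bibitem[Hua19]{Hua19} S.~Huang, \emph{On the long-time behavior of immortal Ricci flows}, preprint, 2019.

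\bibitem[Kot13]{Kot13} B.~L. Kotschwar, \emph{A local version of Bando's theorem on the real-analyticity of solutions to the Ricci flow}, Bull. Lond. Math. Soc. \textbf{45} (2013), 153--158.

\bibitem[Lau10]{Lau10} J.~Lauret, \emph{Einstein solvmanifolds are standard}, Ann. of Math. (2) \textbf{172} (2010), 1859--1877.

\bibitem[Lot07]{Lot07} J.~Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. \textbf{339} (2007), 627--666.

\bibitem[Lot10]{Lot10} J.~Lott, \emph{Dimensional reduction and the long-time behavior of Ricci flow}, Comment. Math. Helv. \textbf{85} (2010), 485--534.

\bibitem[Nom60]{Nom60} K.~Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. (2) \textbf{72} (1960), 105--120.

\bibitem[Per02]{Per02} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

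\bibitem[Ruh82]{Ruh82} E.~A. Ruh, \emph{Almost flat manifolds}, J. Differential Geom. \textbf{17} (1982), 1--14.

\bibitem[Shi89]{Shi89} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989), 223--301.

\end{thebibliography}

\end{document}
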